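\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath, amssymb}

\newtheorem*{thm}{Theorem}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Define}[Thm]{Definition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Inv}{\mathcal{O}}
\newcommand{\Sn}{\mathfrak{S}_n}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\wt}{wt}

\title{Automorphisms of character varieties in higher rank}
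\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every $n\ge 3$, the automorphism group of the $\SL_n(\C)$ character variety of a closed orientable surface of genus at least two is generated by mapping classes, duality, and tensor products with $n$-torsion characters. This extends a theorem of March\'e and Simon from $\SL_2$ to all ranks. The main step shows that the image of a twist flow under an automorphism is compatible with the unitary real structure, so that it can be studied in the rank one group $\SU(n-1,1)$.
\end{abstract}

\maketitle

\section{Introduction}

Fix a closed oriented surface $\Sigma$ of genus $g\ge 2$ with fundamental group $\pi$. We write $\Mod(\Sigma)=\Out(\pi)$ for its mapping class group, orientation reversing classes included, and we consider the affine variety
\[
X=\Hom(\pi,\SL_n(\C))\git\SL_n(\C).
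\]
A general principle, going back to Ivanov's work on the curve complex \cite{Iv}, predicts that an object as rich as $X$ has hardly more symmetries than the surface.

Three kinds of automorphisms of $X$ are visible. One can precompose a representation with an automorphism of $\pi$. One can multiply it by a morphism from $\pi$ to the $n$-th roots of unity, that is, by an element of $H^1(\Sigma,\Z/n\Z)$. Finally one can replace it by its dual $\iota(\rho)={}^t\!\rho^{-1}$. We prove that there is nothing else.

\begin{thm}
For all $n\ge 3$ and $g\ge 2$, the natural map
\[
H^1(\Sigma,\Z/n\Z)\rtimes\bigl(\Mod(\Sigma)\times\langle\iota\rangle\bigr)\longrightarrow\Aut(X)
\]
is an isomorphism onto the group of algebraic automorphisms of $X$.
\end{thm}

It follows that the component of the trivial representation in the $\PGL_n(\C)$ character variety has automorphism group $\Mod(\Sigma)\times\Z/2\Z$ (Corollary \ref{pgl}). We do not treat simple groups of other types.

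For $n=2$, where $\iota$ acts trivially, the group $\Aut(X)$ was computed by March\'e and Simon \cite{MS1}. El'-Huti \cite{El} had dealt with cubic surfaces of Markov type, and Kim \cite{Ki} has since obtained a relative version for punctured surfaces. All these results concern $\SL_2$, and we know of no earlier one for any $n\ge3$.

Like \cite{MS1}, we use valuations to produce an action on the curve complex. The proof there relies on the basis of multicurves and on the fact that a valuation gives an action of $\pi$ on a tree. For $n\ge 3$ a valuation gives an action on a building, which in general has nothing to do with simple curves. Our idea is to recover a tree from the real form $\SU(n-1,1)$, which has rank one and whose characters are Zariski dense in $X$. An automorphism sends the twist flow along a simple curve to some algebraic flow. If a general trajectory of this flow can be drawn inside $\SU(n-1,1)$, then it degenerates to an action on a tree, and a simple curve appears.

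The difficulty is to show that the new flow is real. The relevant real structure is the composite of $\iota$ with complex conjugation, so we need to recognize $\iota$ intrinsically. We shall see that it exchanges the two ends of the flow. This was suggested by the theorem of Goncharov and Shen \cite{GS} which relates duality to the Donaldson--Thomas transformation of a punctured surface; Lemma \ref{duality} is a variant of their result, for which we give a direct proof. We work with the coordinates of Fock and Goncharov \cite{FG}, and the piecewise linear viewpoint comes from \cite{FG,GHKK}. Our bending flows are versions of the eruption and shearing flows of \cite{SWZ}, and statements close to Lemma \ref{brackets} appear in \cite{SZ,BK,BSZ}. Residues of the Poisson bracket at valuations were studied for $\SL_2$ in \cite{MS2}.

Section \ref{twists} collects elementary facts on twist flows. Section \ref{reality}, the longest, proves the reality statement. In Section \ref{rankone} we use $\SU(n-1,1)$ to make $\Aut(X)$ act on the curve complex, and in Section \ref{kernel} we compute the kernel of this action.

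\section{Twist flows and weights}\label{twists}

From now on $n\ge 3$ and $G=\SL_n(\C)$. The variety $X$ is irreducible and normal, of dimension $N=(2g-2)(n^2-1)$. Irreducible characters form a smooth open subset $X^s$ whose complement has codimension at least two \cite{Si,BS}. It carries Goldman's symplectic form $\omega$ \cite{Go1}, whose Poisson bracket extends uniquely to an algebraic closure $K$ of $\C(X)$. We write $\{\log f,h\}$ for $\{f,h\}/f$, and $t_\alpha(\rho)=\Tr\rho(\alpha)$. A \emph{general} (resp.\ \emph{very general}) point is one outside a finite (resp.\ countable) union of proper subvarieties.

Let $T\subset G$ be the diagonal torus and $T^{\rm reg}$ the set of its elements with distinct entries. Weights and coweights of $T$ are seen as vectors of $\R^n$ with zero sum, and dominant means non-increasing. We denote by $e_i$ the weights of $\C^n$, and set $\varpi_i=e_1+\dots+e_i$.

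A \emph{curve} is an isotopy class of essential simple closed curves, oriented and based when necessary. For a curve $\gamma$, put
\[
Y_\gamma=\{\rho\in\Hom(\pi,G)\mid\rho(\gamma)\in T^{\rm reg}\},\qquad X_\gamma=Y_\gamma\git T.
\]
Thus $X_\gamma$ is the \'etale cover of an open subset of $X$ obtained by ordering the eigenvalues $\lambda=(\lambda_1,\dots,\lambda_n)$ of $\rho(\gamma)$.

\begin{Lem}[Monodromy of eigenvalues]\label{galois}
The variety $X_\gamma$ is irreducible, and its function field $K_\gamma\subset K$ has Galois group $\Sn$ over $\C(X)$.
\end{Lem}

\begin{proof}
It suffices to find a section of the map $X\to T/\Sn$. Let $u^-$ be the lower unipotent Jordan block, and let $u$ range over the upper unipotent matrices which differ from the identity in the last column only. The characteristic polynomial of $u^-u$ identifies this affine space with $T/\Sn$. For a fixed $d\in T^{\rm reg}$, the matrices $u^-d$ and $d^{-1}u$ are conjugate to $d$ and $d^{-1}$, polynomially in $u$, so $u^-u$ is a commutator, polynomially in $u$. We conclude because $\pi$ surjects onto the free group $F_2$ in such a way that $\gamma$ goes to a generator or to the commutator of the two generators.
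\end{proof}

The torus $T$ acts on $Y_\gamma$ and $X_\gamma$ by \emph{twisting}: cut the local system along $\gamma$ and reglue it by $t\in T$. When $\gamma$ separates, this sends the pair of restrictions $(\rho_1,\rho_2)$ to $(\rho_1,t\rho_2t^{-1})$. Every $h\in\C[X_\gamma]$ is a sum of homogeneous components $h_\nu$, and we call $\nu$ a \emph{weight} of $h$ for $\gamma$ if $h_\nu\ne0$. By Goldman \cite{Go2}, with suitable conventions for $\omega$ and for the two sides of $\gamma$,
\begin{equation}\label{goldman}
\{h_\nu,\log\lambda_i\}=\nu_i\,h_\nu .
\end{equation}
The Dehn twist along $\gamma$ and its inverse multiply $h_\nu$ by $\lambda^{\pm\nu}$.

Let $\Inv_\gamma\subset\C[X]$ be the subalgebra of functions of weight zero. The weights of any $h\in\C[X]$ form an $\Sn$-stable set. Hence for every coweight $\eta\neq0$,
\begin{equation}\label{bounded}
h\in\Inv_\gamma\iff\langle\nu,\eta\rangle\le0\ \text{ for all weights $\nu$ of $h$.}
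\end{equation}
We call \emph{Fuchsian} the $(n-1)$-th symmetric power of a discrete faithful representation in $\SL_2(\R)$.

\begin{Lem}[Weights of a curve]\label{weights}
Suppose that $\delta$ meets $\gamma$ minimally in $m\ge1$ points, with signs $\epsilon_1,\dots,\epsilon_m$. The weights of $t_\delta$ for $\gamma$ are all the sums $\epsilon_1e_{i_1}+\dots+\epsilon_me_{i_m}$, and the corresponding components do not vanish at Fuchsian points.
\end{Lem}

\begin{proof}
After twisting, $t_\delta=\Tr(M_1t^{\epsilon_1}\cdots M_mt^{\epsilon_m})$, where the $M_k$ are the transition matrices between eigenbases of the successive lifts of $\gamma$ crossed by a lift of $\delta$. At a Fuchsian point these lifts bound strictly nested intervals of the circle. After reordering the eigenbases and changing signs, the transition matrices in $\SL_2(\R)$ therefore have positive entries, up to one global sign, and so do their symmetric powers. No cancellation occurs in the trace.
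\end{proof}

\begin{Define}[Twist space]
We denote by $V_\gamma$ the $\Q$-span of the differentials $d\log\lambda_i$ in $\Omega^1_{K/\C}$.
\end{Define}

The Galois group of $K/\C(X)$ acts on $V_\gamma$ through the standard representation of $\Sn$, which is faithful and absolutely irreducible.

\begin{Lem}[Twist spaces detect disjointness]\label{disjoint}
\leavevmode
\begin{itemize}
\item[(i)] The spaces $V_\gamma$ and $V_\delta$ are orthogonal for the bracket if and only if $i(\gamma,\delta)=0$. In particular $V_\gamma$ determines $\gamma$.
\item[(ii)] If $\gamma$ and $\delta$ are disjoint and distinct, the Galois modules $V_\gamma$ and $V_\delta$ are not isomorphic.
\end{itemize}
\end{Lem}

\begin{proof}
Part (i) follows from \eqref{goldman} and Lemma \ref{weights}. If the modules in (ii) were isomorphic, we would have $K_\gamma=K_\delta$. The eigenvalues of $\gamma$, being integral over $\C[X]$ with product $1$, would be units on the normal variety $X_\delta$. Choose a curve disjoint from $\delta$ which meets $\gamma$ at least twice. Twisting a Fuchsian point along it gives a morphism $T\to X_\delta$, which pulls back units to monomials. So $t_\gamma$ pulls back to a sum of at most $n$ monomials, whereas Lemma \ref{weights} provides more.
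\end{proof}

We regard automorphisms of $X$ as automorphisms of $\C[X]$. More generally, a \emph{symmetry} is a linear or antilinear ring automorphism $\psi$ of $\C[X]$ which preserves the bracket up to sign. We extend it to $K$; the space $\psi(V_\gamma)$ does not depend on the extension. A symmetry transports twisting to an algebraic action of $T$ on a cover of an open subset of $X$, with Hamiltonians $\pm\log\psi(\lambda_i)$.

\begin{Prop}[Recognizing a twist]\label{recognize}
Let $\psi$ be a symmetry and $\Gamma$ a set of pairwise disjoint curves. If $\psi(\Inv_\gamma)$ contains $t_\alpha$ for every loop $\alpha$ in $\Sigma\setminus\Gamma$, then $\psi(V_\gamma)=V_\delta$ for some $\delta\in\Gamma$.
\end{Prop}

\begin{proof}
At a Fuchsian point, hence at a general one, the curves of $\Gamma$ have distinct eigenvalues and the restrictions to the components of $\Sigma\setminus\Gamma$ are irreducible. The characters with the same restrictions are then obtained by twisting along $\Gamma$, and they form the bijective image of a torus isogenous to $T^\Gamma$. By hypothesis the transported action moves our point within this set. A morphism between tori is a translate of a homomorphism, so the Hamiltonian field of $\log\psi(\lambda_i)$ is, at each general point, a rational combination of the twist fields along $\Gamma$. The coefficients are algebraic functions, so they are constant. Thus $\psi(V_\gamma)$ is an irreducible submodule of $\bigoplus_{\delta\in\Gamma}V_\delta$, and Lemma \ref{disjoint}(ii) shows that it is one of the summands.
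\end{proof}

\section{Reality of twist flows}\label{reality}

Let $\sigma$ be the real structure $\rho\mapsto{}^t\bar\rho^{-1}$ of $X$. It acts on functions by $\sigma(h)(\rho)=\overline{h({}^t\bar\rho^{-1})}$, and both $\sigma$ and $\iota$ preserve the bracket. This section is devoted to the following statement.

\begin{Thm}[Reality]\label{real}
Every $\phi\in\Aut(X)$ is a symmetry, and $\sigma$ preserves $\phi(V_\gamma)$ for every curve $\gamma$.
\end{Thm}

We fix an auxiliary curve $\beta$ which separates $\Sigma$ into $\Sigma_1$ and $\Sigma_2$. In this section, weights and eigenvalues $\lambda_i$ refer to $\beta$ unless we say otherwise.

\subsection{Monomials}
Let $U$ and $U^-$ be the groups of upper and lower unipotent matrices. A \emph{decorated flag} $E\in G/U$ is a sequence of non-zero decomposable vectors $E^i\in\Lambda^i\C^n$ defining a complete flag. We consider pairs $(\rho_1,E)$, where $\rho_1$ is a representation of $\pi_1(\Sigma_1)$ such that $\rho_1(\beta)E^i=\lambda_1\cdots\lambda_i\,E^i$ for some $\lambda\in T$.

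Think of $\beta$ as a puncture and choose an ideal triangulation of $\Sigma_1$. For each triangle, transport $E$ from the base point along $\beta$, then into the triangle through its three corners. This gives decorated flags $A,B,C$. To the triangle and a triple of integers $0\le i,j,k<n$ with sum $n$ we attach an index $p$, and we set
\[
a_p=A^i\wedge B^j\wedge C^k,\qquad \wt(p)=\varpi_i+\varpi_j+\varpi_k .
\]
A triple containing $0$ involves only one edge, and we keep it in only one of the two adjacent triangles. There are $(n^2-1)|\chi(\Sigma_1)|$ indices. Changing the paths along $\beta$ multiplies $a_p$ by a monomial in $\lambda$.

The group $G$ acts freely on the pairs, and on the triples, of decorated flags for which all such determinants are non-zero, and the determinants identify the quotient with a torus (\cite[Section 9]{FG}, \cite[Section 5]{GTZ}). Gluing triangles in the universal cover, we find that the conjugacy classes of pairs $(\rho_1,E)$ with all $a_p\ne0$ form a torus $\A_1$ with coordinates $(a_p,\lambda)$.

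Make the same construction on $\Sigma_2$ with the \emph{dual} representation, whose eigenvalues we call $\lambda^{-1}$, and form the torus $\A=\A_1\times_T\A_2$. Normalize both decorated flags to be standard. A point of $\A$ is then a pair $(\rho_1,\rho_2)$, modulo conjugation by $U\times U^-$, such that $\rho_1(\beta)\in U\lambda$ and $\rho_2(\beta)\in\lambda U^-$. If $\lambda\in T^{\rm reg}$, it has a unique representative with $\rho_1(\beta)=\rho_2(\beta)=\lambda$. This identifies the part of $\A$ above $T^{\rm reg}$ with an open subset of $Y_\beta$.

An integer vector $c=(c_p)$ is \emph{balanced} if $\sum c_p\wt(p)$ takes the same value $\kappa(c)$ on the two sides. This means that $a^c=\prod a_p^{c_p}$ is invariant under conjugation by $T$, and $a^c$ then has weight $\kappa(c)$. The vectors $\wt(p)$ span the space of weights and take the same values on the two sides. So the balanced vectors with positive entries span the space of balanced vectors, and for them $\kappa(c)$ is strictly dominant. The \emph{monomials} $a^c\lambda^\nu$ with $c$ balanced form a free abelian group $\M$ of rank $N$, and $K_\beta$ is the fraction field of $\C[\M]$. The formulas defining $\iota$ and $\sigma$ preserve $Y_\beta$, which extends them to $K_\beta$.

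Over the triangle of an index $p=(i,j,k)$ we have $\C^n=W_A\oplus W_B\oplus W_C$, where the summands are defined by $A^i,B^j,C^k$. Let $P_A,P_B,P_C$ be the projectors, and draw the tripod joining the centre of the triangle to its corners. To \emph{bend} along $p$ for a time $s$ is to cut along the legs and to reglue, turning around the centre, by
\[
\exp s(P_A-\tfrac in),\qquad \exp s(P_B-\tfrac jn),\qquad\exp s(P_C-\tfrac kn).
\]
The product of these maps is $1$. Moreover $P_A$ preserves the whole flag $A$, with constant diagonal part, and similarly for $B$ and $C$. We thus get a new pair $(\rho_1,E)$, in which $\lambda$ is multiplied by $\exp(\pm s\wt(p))$, the sign being independent of $p$.

\emph{Bending multiplies each $a_q$ by $e^{rs}$ for a rational constant $r$.} Indeed, transport along $\beta$ only rescales decorations by such factors, which settles the case where $q$ lies in another triangle. If $q=(i',j',k')$ lies in the same triangle, one of the inequalities $i'\le i$, $j'\le j$, $k'\le k$ holds, say $j'\le j$. Compute $a_q$ in the region between the legs $A$ and $C$. Only $B^{j'}$ has to cross a leg, and it lies in $\Lambda^{j'}W_B$, on which the gluing maps are scalar. Bendings are therefore translations by one-parameter subgroups of $\A_1$.

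\begin{Lem}[Constant brackets]\label{brackets}
For $x,\tilde x\in\M$, the bracket $\{\log x,\log\tilde x\}$ is a rational constant, and this pairing is non-degenerate. On each side of $\beta$, the Hamiltonian flow of $\log a^c$ bends the local system along all the tripods, at speeds proportional to the $c_p$.
\end{Lem}

\begin{proof}
By \cite{Go1,Go2}, a cotangent vector to $X^s$ is a $1$-cycle with coefficients in the adjoint local system. Its Hamiltonian vector is the infinitesimal bending along this cycle, and the bracket is the intersection number weighted by the trace form.

As $\lambda$ is regular, the off-diagonal part of the adjoint local system has no cohomology on a collar of $\beta$. So tangent vectors are represented by $1$-forms which are diagonal there. Extend the legs of the tripod $p$ to the base point, within its half of the collar, along the paths used to transport $E$. Differentiating the determinant shows that $d\log a_p$ is integration along this tripod, with the traceless parts of $P_A,P_B,P_C$ as coefficients.

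In the half-collar of $\Sigma_1$ these coefficients are upper triangular with constant rational diagonal. Their strictly upper triangular parts can be closed up, before reaching $\beta$, by a strictly upper triangular chain on a parallel copy of $\beta$; this does not affect the integrals of our forms. The same holds in $\Sigma_2$ with lower triangular matrices. If $c$ is balanced, the diagonal parts cancel at the base point, and we obtain a cycle representing $d\log a^c$. Outside the collar it is a sum of tripods, whence the description of the flow.

Draw two such cycles with different base points. Their intersections in the half-collars contribute constants, since the trace form on triangular matrices only sees the diagonals. Their intersections in the triangles contribute constants by the computation preceding the lemma. Brackets involving $\lambda$ are given by \eqref{goldman}, and non-degeneracy follows from that of $\omega$.
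\end{proof}

\begin{Cor}[Automorphisms are symmetries]\label{symplectic}
Every automorphism of $X$ preserves $\omega$ up to sign.
\end{Cor}

\begin{proof}
The form $\omega$ extends to the smooth locus $X^{\rm sm}$. Over $K_\beta$ it is a constant combination of forms $d\log x\wedge d\log\tilde x$, so it has logarithmic poles on every normal crossings compactification of $X^{\rm sm}$. The same is then true of its image under an automorphism. Logarithmic forms inject in cohomology \cite[3.2.13--14]{De}, so it is enough to check that $H^2(X^{\rm sm},\Z)$ has rank at most one.

Now $X^s$ is homeomorphic to the moduli space of stable $\SL_n$-Higgs bundles \cite{Si}. Let $\mathcal N$ be the moduli space of stable bundles with trivial determinant. As $n\ge3$, the complement of $T^*\mathcal N$ in the Higgs moduli space has codimension at least two \cite[Theorem II.6]{Fa}. Non-stable bundles also have codimension at least two among all $\SL_n$-bundles, so $b_2(\mathcal N)=1$ by \cite{AB}.
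\end{proof}

\begin{Lem}[Duality inverts monomials at infinity]\label{duality}
Let $c$ be balanced with positive entries and let $x\in\M$. Along a very general trajectory of $\log a^c$, the function $x\,\iota(x)$ tends to $1$ as the time tends to $\pm\infty$.
\end{Lem}

\begin{proof}
The two sides are treated alike, so we work on $\Sigma_1$. At a vertex $A$ of the lifted triangulation, let $Q_A^l$ be the projector onto the sum of the first $l$ eigenlines along the others. For $p=(i,j,k)$, multiplying the two determinants gives
\[
\Phi_p:=a_p\,\iota(a_p)=\det(Q_A^i+Q_B^j+Q_C^k).
\]
We must show that all these functions tend to $1$.

First bend a very general point along a single tripod $p$, and let the time go to $+\infty$ or to $-\infty$. Turn around all the vertices in the same, suitably chosen, direction. Up to scalars the gluing maps then have the form $u^P=uP+1-P$ with $u\to0$. The lifts of the tripod cut the universal cover into regions, and in each of them we use the trivialization of the initial local system.

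The complements of the subspace defined by $A^l$ form an affine space, on which the gluing maps at $A$ act by affine maps which stay bounded as $u\to0$. The kernel of $Q_A^l$ is the fixed point of the holonomy around $A$. The linear part of this holonomy has eigenvalues $u^m\lambda_a/\lambda_b$, with $m\ge0$, $a\ne b$ and $\lambda$ the initial value, and they stay away from $1$. Therefore $Q_A^l$ is bounded in every region adjacent to $A$. Moreover $Q_A^i=P_A+O(u)$ just after the leg with projector $P_A$, because $u^{P_A}$ contracts the complements of $W_A$ towards $\ker P_A$.

In a triangle containing the tripod, name the vertices so that the chosen direction crosses the legs in the cyclic order $A,B,C$. The map $Q_A^i-P_A$ has two blocks, $W_B\to W_A$ and $W_C\to W_A$, which are $O(u)$ after the leg $A$. Crossing the leg $B$ divides the first by $u$, and crossing the leg $C$ divides the second by $u$. So $Q_A^i$ is bounded in all three regions, and so are $Q_B^j$ and $Q_C^k$. In the region following the leg $A$, the blocks $W_B\to W_A$, $W_C\to W_A$ and $W_B\to W_C$ of their sum are $O(u)$, and the diagonal blocks are identities. Hence $\Phi_p\to1$.

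The other $\Phi_q$ stay bounded. This is clear if $q$ lies in another triangle, since the latter is contained in one region. Let $q=(i',j',k')$ lie in the same triangle, with $j'\le j$ say. Then $Q_B^{j'}=Q_B^{j'}|_{W_B}\circ Q_B^j$ is bounded in all three regions, because the gluing maps are scalar on $W_B$. So the three projectors defining $\Phi_q$ are bounded in the region adjacent to $A$ and $C$.

Now bend along all the tripods, with parameters $u_p$ and times of the same sign. Then $\Phi_q$ is a rational function of fractional powers of the $u_p$. Its poles lie on the coordinate hyperplanes or on the hypersurfaces $\lambda_a=\lambda_b$. The former have just been excluded. The latter avoid the origin, because $(\lambda_a/\lambda_b)^{\pm1}$ is proportional to a non-constant monomial with non-negative exponents. So $\Phi_q$ is holomorphic at the origin, and it equals $1$ on $\{u_q=0\}$.
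\end{proof}

\begin{Lem}[Leading components]\label{leading}
\leavevmode
\begin{itemize}
\item[(i)] Let $\tau$ be a strictly dominant integral coweight and $h\in\C[X]$. If $\nu$ is the only weight of $h$ maximizing $\langle\nu,\tau\rangle$, then $h_\nu\in\C[\M]$.
\item[(ii)] Let $c$ be balanced with non-negative entries, and $\kappa=\kappa(c)$. There exists $h\in\C[X]$ with $h_\kappa=a^c$, all of whose weights occur in the irreducible $G$-module $L_\kappa$ of highest weight $\kappa$.
\end{itemize}
\end{Lem}

\begin{proof}
(i) As $h_\nu$ is regular on $Y_\beta$, we only need to exclude poles along the hypersurfaces $\lambda_a=\lambda_b$ of $\A$. These are irreducible since $n\ge3$. The symmetric power of a finite area hyperbolic structure on $\Sigma_1$, with the osculating flags of the Veronese curve, gives a point of $\A_1$ where $\lambda$ is scalar and $\rho_1$ is irreducible. The same holds for $\Sigma_2$. So $\rho_1$ and $\rho_2$ are irreducible at a general point of each hypersurface. We work near such a point.

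Write $\rho_1(\beta)=u\lambda$ and $\rho_2(\beta)=\lambda u^-$, and put $t=z^\tau$ and $M=u\lambda\,(tu^-t^{-1})$. As $z\to\infty$ we have $M\to\rho_1(\beta)$ and $t^{-1}Mt\to\rho_2(\beta)$. The boundary holonomy is a submersion at irreducible representations \cite{Go1}. So there are deformations $\rho_1^z,\rho_2^z$ with boundary holonomies $M$ and $t^{-1}Mt$, which are holomorphic in $1/z$ and in the point of $\A$. They define a representation $\rho^z=(\rho_1^z,t\rho_2^zt^{-1})$ of $\pi$.

Suppose that $\lambda$ is regular. Then $M$ and $t^{-1}Mt$ are conjugated to the same diagonal matrix by matrices $k_1,k_2$ which converge to elements of $U$ and $U^-$. Thus $tk_2=k_1t'$ with $t'\in T$, and the diagonal entries of this equation give $t'/t\to1$. So $\rho^z$ is conjugate to the twist by $t'$ of a point of $Y_\beta$ converging to ours, and
\[
z^{-\langle\nu,\tau\rangle}h(\rho^z)\longrightarrow h_\nu(\rho_1,\rho_2).
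\]
Hence $h_\nu$ is a Laurent coefficient of $z\mapsto h(\rho^z)$, and such a coefficient is holomorphic across the hypersurface.

(ii) The factor of $a^c$ coming from $\Sigma_1$ makes sense for any $E\in G/U$. It is a $G$-invariant regular function of $(\rho_1,E)$, homogeneous of weight $\kappa$ in $E$. It is therefore given by a covariant $\xi_1(\rho_1)\in L_\kappa^*$, evaluated on the highest weight vector when $E$ is standard. Dually, the other factor is the highest weight coordinate of a covariant $\xi_2(\rho_2)\in L_\kappa$. Take $h=\langle\xi_1,\xi_2\rangle$.
\end{proof}

\subsection{Flows on valuations}
Valuations are real valued and trivial on $\C^*$. As in \cite{MS1} they behave like degrees: $y(f+h)\le\max(y(f),y(h))$. A homomorphism $y:\M\to\R$ defines a \emph{monomial} valuation on $K_\beta$, which assigns to a Laurent polynomial the largest value of its monomials. For each $h$, the value $y(h)$ is a Lipschitz function of $y$. A term of a sum \emph{dominates} if its value is larger than those of the other terms.

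\begin{Define}[Poisson valuations]
A valuation $y$ on $K$ is \emph{Poisson} if there are $z_1,\dots,z_N\in K^*$ with $\Q$-independent values such that $y(\{\log z_i,\log z_j\})\le0$ for all $i,j$.
\end{Define}

\begin{Lem}[Poisson valuations are monomial]\label{poisson}
If $y$ is Poisson, then $y(\{\log f,\log h\})\le0$ for all $f,h\in K^*$. The residue $[f,h]_y\in\C$ of this bracket is a bilinear function of $y(f)$ and $y(h)$. A valuation on $K$ is Poisson if and only if it is injective on $\M$, and its restriction to $K_\beta$ is then monomial.
\end{Lem}

\begin{proof}
The valued field $K$ embeds in the field of Hahn series in the monomials $z^m$, $m\in\Q^N$, as the latter is algebraically closed. The derivations $z_i\partial_{z_i}$ act there term by term. The first two assertions follow from
\[
\{\log f,\log h\}=\sum_{i,j}\{\log z_i,\log z_j\}\,(z_i\partial_{z_i}\log f)\,(z_j\partial_{z_j}\log h).
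\]
In particular the non-degenerate pairing of Lemma \ref{brackets} factors through $y$, so $y$ is injective on $\M$. For the converse, take for the $z_i$ a basis of $\M$.
\end{proof}

Now fix $\phi\in\Aut(X)$ and a curve $\gamma$. Let $\mu_1,\dots,\mu_n$ be the images under $\phi$ of the eigenvalues of $\gamma$. We set $f=(\sum\mu_i)(\sum\mu_i^{-1})\in\C[X]$, and for $h\in\C[X]$,
\[
w(h)=\max\{\nu_1-\nu_n\mid\nu\text{ is a weight of }\phi^{-1}(h)\text{ for }\gamma\}.
\]
By \eqref{bounded} we have $\phi(\Inv_\gamma)=\{h\mid w(h)\le0\}$.

\begin{Lem}[Flow lines]\label{flow}
Let $y$ be a Poisson valuation. There is a continuous path $(y_s)_{s\in\R}$ of monomial valuations on $K_\beta$, with $y_0=y$, such that:
\begin{itemize}
\item[(a)] for $s$ outside a countable subset of $\R^*$, the valuation $y_s$ is injective on $\M$ and $\frac{d}{ds}y_s(h)=[f,h]_{y_s}$ for all $h\in K_\beta^*$;
\item[(b)] for non-zero $h\in\C[X]$, the function $y_s(h)$ is convex in $s$, and $y_s(h)/|s|\to w(h)$ as $s\to\pm\infty$.
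\end{itemize}
\end{Lem}

\begin{proof}
For $i\ne j$, the derivation $\{\log\mu_i/\mu_j,\cdot\}$ is diagonalizable on $R=\phi(\C[X_\gamma])$, with integer eigenvalues which are not all zero. An eigenvector $h$ with eigenvalue $k$ satisfies $[\mu_i/\mu_j,h]_y=k$, so $y(\mu_i)\ne y(\mu_j)$. Number the $\mu_i$ by decreasing values and put $D=\{\log\mu_1/\mu_n,\cdot\}$.

Decompose $h\in R$ into eigenvectors $h_k$ of $D$. Each of them is obtained by applying a polynomial in $D$ to $h$, and $D$ does not increase $y$, so $y(h)=\max y(h_k)$. Hence
\[
y_s(h)=\max_k\,\bigl(y(h_k)+sk\bigr)
\]
is a path of valuations on $R$ passing through $y$. It satisfies (b) because the weights of an element of $\C[X]$ are stable under $\Sn$.

The field $K_\beta$ generates a finite Galois extension $L$ of the fraction field of $R$. The valuations of $L$ above a compact piece of our path form a compact space, whose quotient by the Galois group is that piece. Paths lift through quotients by finite groups \cite[Theorem II.6.2]{Br}, so we may extend $y_s$ continuously to $L$, with $y_0=y$.

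Choose eigenvectors $z_1,\dots,z_N$ whose values under $y$ are independent. Their values under $y_s$ remain independent outside a countable set of times. The values of $\{\log z_i,\log z_j\}$ and of the $\mu_i$ do not depend on $s$, as these elements have eigenvalue zero. So at such times the extensions of $y_s$ to $K$ are Poisson, and $y_s(f)=y_s(\mu_1/\mu_n)$. The formula in (a) thus holds for monomials in the $z_i$. Any $h\in L^*$ has a power equal to such a monomial times $C+\varepsilon$, with $C\in\C^*$ and $y_s(\varepsilon)<0$. This inequality persists near $s$, so the formula holds for $h$. Finally $y_s$ is monomial on $K_\beta$ at these times by Lemma \ref{poisson}, and at all times by continuity.
\end{proof}

\begin{Prop}[The ends of the flow are real]\label{ends}
We have $w\circ\iota=w$ and $w\circ\sigma=w$.
\end{Prop}

\begin{proof}
We construct a flow line whose future is straight in the coordinates $\M$ and whose past is straight in the coordinates $\iota(\M)$.

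\emph{The starting point.}
Choose a strictly dominant integral coweight $\tau$ which separates the weights of $f$. Let $\nu$ be the weight of $f$ maximizing $\langle\nu,\tau\rangle$. It is dominant, and $F=f_\nu$ lies in $\C[\M]$ by Lemma \ref{leading}. Since $\iota(F)$ is regular on $Y_\beta$, there is a power $\Delta$ of $\prod_{a\ne b}(\lambda_a-\lambda_b)$ such that $\Delta F\in\C[\iota(\M)]$.

For $c$ balanced with positive entries, consider the monomial valuation
\[
v_c(x)=\{\log x,\log a^c\}\qquad(x\in\M).
\]
It measures exponential growth along very general backward trajectories of $\log a^c$. Lemma \ref{duality} gives $v_c(x\,\iota(x)-1)<0$, hence $v_c(\iota(x))=-v_c(x)$. As $\iota$ preserves the bracket, this means that
\begin{equation}\label{dualchart}
v_c(x')=-\{\log x',\log\iota(a^c)\}\qquad(x'\in\iota(\M)).
\end{equation}
Two distinct monomials of the same weight have the same brackets with the $\lambda_i$. By non-degeneracy, $v_c$ separates them unless $c$ lies in a certain hyperplane. Fix $c$ so that $v_c$ separates the monomials of $F$ in $\M$, and those of $\Delta F$ in $\iota(\M)$. Call $x_0$ and $x_0'$ those of largest value. Let $\kappa=\kappa(c)$ and let $h$ be given by Lemma \ref{leading}(ii). Note that $v_c(\lambda_i)=-\kappa_i$.

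Every homomorphism $y:\M\to\R$ close enough to $v_c$ has the following properties:
\begin{itemize}
\item $x_0$ dominates in $F$, and $x'_0$ dominates in $\Delta F$;
\item $y(\iota(x))=-y(x)$ for all $x\in\M$;
\item $y(\lambda_1)<\dots<y(\lambda_n)$.
\end{itemize}
Take an injective one, and add $r\langle\nu',\tau\rangle$ to the value of every monomial of weight $\nu'$. The three properties persist, and so does injectivity for all but countably many $r$. Call $y$ the result, for a large $r$, and let $y_s$ be the flow line of an extension of $y$ to $K$.

By Lemma \ref{flow}(a), the velocity of $y_s$ in $\Hom(\M,\R)$ belongs to a finite set independent of $r$. Hence \emph{on any given compact interval of time, $F$ dominates in $f$ and $a^c$ dominates in $h$ as soon as $r$ is large enough.} Below, derivatives are taken outside the exceptional countable set.

\emph{Step 1: for large $r$, the component $F$ dominates in $f$ at all times.}
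Put $\ell(s)=(y_s(\lambda_i))_i$. By \eqref{goldman}, $\ell'(s)$ is the weight of the dominating component of $f$. The vector $\ell(0)$ does not depend on $r$. Choose $S>0$ such that for $s\ge S$ the coordinates of $\ell(0)+s\nu$ are distinct, in an order refining that of $\nu$. For large $r$ we have $\ell'=\nu$ on $[-1,S+1]$.

The function $\max_{\varsigma\in\Sn}\langle\varsigma\ell(s),\tau\rangle$ is convex, since it agrees outside the exceptional set with a positive combination of the functions $y_s(\Tr\Lambda^k\rho(\beta))$. Its slope is $\langle\nu',\tau\rangle$ for some weight $\nu'$ of $f$, and takes its largest possible value on $[S,S+1]$. So for $s\ge S$ the decreasing rearrangement of $\ell(s)$ has velocity $\nu$. As $\nu$ is dominant the coordinates never meet again, and $\ell'=\nu$. The same argument with $-\tau$ applies to $s\le0$. We conclude that
\[
\ell(s)=\ell(0)+s\nu\qquad\text{and}\qquad\tfrac{d}{ds}y_s=[F,\cdot\,]_{y_s}.
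\]

\emph{Step 2: the future.}
Let $v$ be the monomial valuation $v(x)=\{\log x_0,\log x\}$. Given $S'>0$, for $r$ large the function $y_s(a^c)=y_s(h)$ is convex on $[0,S']$. Its slope is $v_c(x)$, where $x$ is the dominating monomial of $F$. This slope is at most $v_c(x_0)$, with equality at $s=0$. So $x_0$ keeps dominating, and $y_s=y+sv$ on $\M$ for $s\in[0,S']$.

For any monomial $x$ of $F$ we thus have $y(x_0/x)+S'v(x_0/x)\ge0$. The first term does not depend on $r$ and $S'$ is arbitrary, so $v(x_0/x)\ge0$. Now fix a large $r$. As long as $x_0$ dominates, the velocity is $v$ and the lead of $x_0$ does not decrease. Hence $y_s=y+sv$ on $\M$ for all $s\ge0$, and Lemma \ref{flow}(b) gives
\[
w=v\quad\text{on }\C[X].
\]

\emph{Step 3: the past.}
The function $\iota(h)$ has lowest weight $-\kappa$, with component $\iota(a^c)$. Powers of the Dehn twist along $\beta$ multiply its component of weight $\kappa'$ by $\lambda^{k\kappa'}$. For $s\le0$ the coordinates of $\ell(s)$ are strictly increasing. So on any compact interval of negative times, the component of weight $-\kappa$ dominates when $k$ is large. Since $\ell$ is affine, Lemma \ref{flow}(b) shows that $y_s(\iota(a^c))$ is convex for $s\le0$.

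As $\iota$ preserves the set of Poisson valuations, $y_s$ is also monomial with respect to $\iota(\M)$. The dominating monomial of $\Delta$ is the same for all $s\le0$. By \eqref{dualchart}, the slope of $y_s(\iota(a^c))$ is therefore a constant minus $v_c(x')$, where $x'$ is the dominating monomial of $\Delta F$. It takes its least possible value at $s=0$, so by convexity $x'=x_0'$ throughout the past. The velocity on $\iota(\M)$ is thus constant, equal to $[F,\iota(x)]_y=-[F,x]_y=-v(x)$. In other words
\[
y_{-s}(\iota(x))=y(\iota(x))+s\,v(x)\qquad(s\ge0,\ x\in\M).
\]
Lemma \ref{flow}(b) now gives $w\circ\iota=v=w$ on $\C[X]$.

The elements of $\M$ are defined over $\R$, so $v$ is invariant under complex conjugation of coefficients. As $\sigma$ is the composite of this conjugation with $\iota$, we get $w\circ\sigma=w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{real}]
The first assertion is Corollary \ref{symplectic}. By Proposition \ref{ends}, the symmetry $\phi^{-1}\sigma\phi$ preserves $\Inv_\gamma$. Proposition \ref{recognize} with $\Gamma=\{\gamma\}$ shows that it preserves $V_\gamma$.
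\end{proof}

\section{Real rank one and simple curves}\label{rankone}

An irreducible representation whose character is fixed by $\sigma$ preserves a Hermitian form, unique up to a real scalar, and the signature of this form is locally constant. So the set $Z$ of irreducible characters of representations in $\SU(n-1,1)$ is open and closed in the fixed locus of $\sigma$ on $X^s$. It is a totally real manifold of dimension $N$, and each of its non-empty open subsets contains very general points of $X$. We keep the notation $\phi,\gamma,\mu_i$ of the previous section.

\begin{Lem}[A trajectory in $\SU(n-1,1)$]\label{trajectory}
There are an integral coweight $\eta\ne0$ and a very general point of $X$ whose trajectory $\C^*\to X$ under the Hamiltonian $\log\mu^\eta$ maps $\R_{>0}$ into $Z$.
\end{Lem}

\begin{proof}
Pickrell and Xia \cite{PX} proved that the group generated by Dehn twists acts ergodically on the $\SU(n)$ character variety, which is Zariski dense in $X$. The non-constant function $\sum\mu_i=\phi(t_\gamma)$ therefore has a non-zero weight for some curve $\delta$.

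There is a point of $Z$ at which $\delta$ is loxodromic: compose the surjection $\pi\to F_2$ used in Lemma \ref{galois} with a Zariski dense Schottky representation. Perturb it to be very general, and twist it by the translations along the axis of $\delta$. The representation stays in $\SU(n-1,1)$, and $\sum\mu_i$ tends to infinity by \eqref{bounded}. So this function is unbounded on one of the finitely many components of the open subset of $Z$ where the $\mu_i$ are distinct.

Near each point of that component, Theorem \ref{real} shows that $\sigma$ induces an involution of the $\Q$-span of the forms $d\log\mu_i$. If it were always $-1$, the $|\mu_i|$ would be locally constant on the component, hence bounded. So near some point, $\sigma$ fixes $d\log\mu^\eta$ for an integral $\eta\ne0$. The corresponding Hamiltonian field is real there. By analytic continuation, its trajectory through a nearby very general point of $Z$ sends $\R_{>0}$ to the fixed locus of $\sigma$. This trajectory avoids $X\setminus X^s$, which has codimension at least two, so its positive part stays in $Z$.
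\end{proof}

\begin{Thm}[Automorphisms preserve twists]\label{curves}
For every $\phi\in\Aut(X)$ and every curve $\gamma$, there is a curve $\delta$ such that $\phi(V_\gamma)=V_\delta$.
\end{Thm}

\begin{proof}
The path $\R_{>0}\to Z$ of Lemma \ref{trajectory} is semi-algebraic, so it has a semi-algebraic lift to $\Hom(\pi,\SU(n-1,1))$. The Puiseux expansion of this lift at $+\infty$ is a representation of $\pi$ in the group of points of $\SU(n-1,1)$ over a field $\R((z))$. Over this ordered field the Hermitian form still has Witt index one. So the Bruhat--Tits building is a simplicial tree, whose vertex stabilizers are bounded \cite{BT}.

We now apply a classical argument of Stallings. Choose an equivariant map from the universal cover of $\Sigma$ to the tree, transverse to the midpoints of the edges. Their preimage descends to a union of disjoint circles in $\Sigma$. Let $\Gamma$ be the set of isotopy classes of the essential ones. Every loop $\alpha$ in $\Sigma\setminus\Gamma$ fixes a vertex, so $t_\alpha$ is bounded at one end of our trajectory. As the trajectory is very general, \eqref{bounded} applied to $\phi^{-1}(t_\alpha)$ shows that $t_\alpha\in\phi(\Inv_\gamma)$. Proposition \ref{recognize} concludes.
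\end{proof}

By Theorem \ref{curves} and Lemma \ref{disjoint}(i), the group $\Aut(X)$ permutes the curves and preserves disjointness. Every such permutation is induced by a mapping class: this is Ivanov's theorem \cite{Iv}, see also \cite{Lu}. We have obtained the following.

\begin{Cor}\label{reduction}
Every automorphism of $X$ is the composite of a mapping class and of an automorphism which preserves all the spaces $V_\gamma$.
\end{Cor}

\section{Automorphisms fixing every curve}\label{kernel}

In the next two lemmas, $\phi$ is an automorphism preserving every $V_\gamma$.

\begin{Lem}[Action on eigenvalues]\label{eigen}
For each oriented curve $\gamma$, a suitable extension of $\phi$ to $K$ satisfies $\phi(\lambda_i)=\zeta_\gamma\lambda_i^{\epsilon_\gamma}$ for all $i$, with $\zeta_\gamma^n=1$ and $\epsilon_\gamma=\pm1$. Moreover $\phi$ preserves the bracket, and $\epsilon_\gamma$ is the same for all non-separating curves.
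\end{Lem}

\begin{proof}
The action of $\phi$ on $V_\gamma$ normalizes $\Sn$ and preserves the set of its reflections, that is, of transpositions. It thus induces an inner automorphism of $\Sn$. After changing the extension it commutes with $\Sn$, and is a rational scalar $\epsilon_\gamma$. Let $b=\pm1$ be the factor by which $\phi$ multiplies the bracket. By \eqref{goldman}, $\phi$ multiplies weights by $b/\epsilon_\gamma$. It preserves the lattice generated by the weights of all regular functions, so $\epsilon_\gamma=\pm1$. The constants $\phi(\lambda_i)\lambda_i^{-\epsilon_\gamma}$ are equal by equivariance, and their product is $1$.

If $i(\gamma,\delta)=1$, the sets of weights of $t_\delta$ and $t_{\delta^{-1}}$ for $\gamma$ are $\{e_i\}$ and $\{-e_i\}$ in some order. They differ since $n\ge3$, so $\epsilon_\gamma\epsilon_\delta=b$. Considering three curves which pairwise meet once, we get $b=1$. Any two non-separating curves are joined by a chain in which consecutive curves meet once, whence the last assertion.
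\end{proof}

Given a representation $\rho$, we denote by $\rho'$ a semisimple representation whose character is the image of that of $\rho$ under $\phi$. Two tuples of matrices are \emph{similar} if they are simultaneously conjugate, and \emph{transposed} if they become similar when each matrix of one of them is transposed. For a general pair these possibilities exclude each other, because its commutator and the inverse of its commutator have different traces.

\begin{Lem}[One-holed tori]\label{tori}
Assume that $\epsilon=1$ on non-separating curves, and let $\alpha,\delta$ be simple loops crossing once, at the base point. For general $\rho$, the pairs $(\zeta_\alpha^{-1}\rho'(\alpha),\zeta_\delta^{-1}\rho'(\delta))$ and $(\rho(\alpha),\rho(\delta))$ are similar or transposed.
\end{Lem}

\begin{proof}
Arrange that $\zeta_\alpha^{-1}\rho'(\alpha)=\rho(\alpha)$ is diagonal. For the curve $\alpha$, the homogeneous components of $\Tr\Lambda^k\rho(\delta)$ are the principal minors of size $k$ of $\rho(\delta)$. As $\phi$ preserves weights, $\zeta_\delta^{-1}\rho'(\delta)$ and $\rho(\delta)$ have the same principal minors. By a theorem of Hartfiel and Loewy \cite{HL}, these determine a general matrix up to diagonal conjugation and transposition.
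\end{proof}

\begin{Lem}[Pairs determine triples]\label{triples}
Let $(A_1,A_2,A_3)$ be a general element of $G^3$, and let $(A_1',A_2',A_3')\in G^3$. If any two corresponding pairs are similar or transposed, then the triples are similar or transposed.
\end{Lem}

\begin{proof}
Let $T_i$ be the centralizer of $A_i$ in $\PGL_n(\C)$. After transposing and renumbering, the two pairs containing $A_1'$ are similar to their counterparts. So we may assume that $A_1'=A_1$, $A_2'=A_2$ and $A_3'=tA_3t^{-1}$ with $t\in T_1$. The hypothesis on the last pair places $t$ in one of at most two double cosets $T_2kT_3$, which do not depend on $A_1$.

Such a coset is irreducible, of dimension at most $2n-2$. Its general element has distinct eigenvalues: for $d$ diagonal, the polynomial $\det(1-dk)$ has degree at most one in each entry of $d$, so it is square-free. An element with distinct eigenvalues lies in a single maximal torus, and any non-trivial element lies in a family of maximal tori of dimension at most $(n-1)(n-2)$. The maximal tori containing a non-trivial element of the coset thus form a family of dimension at most
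\[
\max\bigl(2n-2,\ 2n-3+(n-1)(n-2)\bigr)<n^2-n.
\]
The general torus $T_1$ is not among them, so $t=1$.
\end{proof}

We can now prove the theorem of the introduction, in the following form.

\begin{Thm}\label{main}
For $n\ge3$ and $g\ge2$ there is an exact sequence
\[
1\to H^1(\Sigma,\Z/n\Z)\to\Aut(X)\to\Mod(\Sigma)\times\langle\iota\rangle\to1,
\]
which is split by the natural actions of $\Mod(\Sigma)$ and $\iota$.
\end{Thm}

\begin{proof}
We first show that the semi-direct product acts faithfully. Suppose that an element acts trivially. Its component in $H^1(\Sigma,\Z/n\Z)$ vanishes because it fixes the trivial representation. Its mapping class fixes every curve, so it is the identity or, in genus two, the hyperelliptic involution $\theta$. Now $\iota$ and $\theta$ send $t_\gamma$ to $t_{\gamma^{-1}}$ for non-separating $\gamma$, and $\theta\iota$ does so for separating $\gamma$. These functions are different, since $X\to T/\Sn$ is onto and $n\ge3$.

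For surjectivity, Corollary \ref{reduction} and Lemma \ref{eigen} reduce us to an automorphism $\phi$ which preserves every $V_\gamma$ and, after composing with $\iota$, has $\epsilon=1$ on non-separating curves. As $X$ is irreducible, each of the alternatives below is the same for all general $\rho$.

Suppose that $g\ge3$, and present $\Sigma$ as a $4g$-gon with opposite sides glued. The sides are generators $\alpha_1,\dots,\alpha_{2g}$ of $\pi$ which pairwise cross once and give a basis of homology. Composing with an element of $H^1(\Sigma,\Z/n\Z)$, we may assume that all $\zeta_{\alpha_i}$ equal $1$. Any three generators span a two-holed torus whose complement is connected, of genus $g-2\ge1$. Every element of $G$ is a commutator, so a general $\rho$ sends these generators to a general triple. By Lemmas \ref{tori} and \ref{triples}, either all corresponding triples of $\rho$ and $\rho'$ are similar, or all are transposed. A general pair has scalar centralizer, so the tuples $(\rho(\alpha_i))$ and $(\rho'(\alpha_i))$ are themselves similar or transposed. In the first case $\phi$ is the identity. In the second $\phi=\theta\iota$, where $\theta$ is the half-turn of the polygon, which inverts every generator.

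Suppose that $g=2$, and cut $\Sigma$ along a curve $\beta$ into two one-holed tori. We may assume that $\zeta=1$ on their standard generators. The automorphism $\theta\iota$ preserves every $V_\gamma$ and exchanges the two cases of Lemma \ref{tori}, so we may assume that $\rho$ and $\rho'$ are similar on the first torus. Then $\phi$ fixes $t_\beta$, so they are also similar on the second. Hence $\phi$ lifts to an automorphism of $X_\beta$ which fixes $\lambda$, preserves weights, and moves each general point by some twist $t\in T$. Take a non-separating curve $\delta$ which meets $\beta$ twice. By Lemma \ref{weights} the weights of $t_\delta$ are $0$ and the roots, and $\phi$ multiplies each component by $\zeta_\delta$. So $t^\nu=\zeta_\delta=1$ for every root $\nu$. This means that $t$ is central, and $\phi$ is the identity.
\end{proof}

\begin{Cor}[The projective group]\label{pgl}
The component $X/H^1(\Sigma,\Z/n\Z)$ of the $\PGL_n(\C)$ character variety has automorphism group $\Mod(\Sigma)\times\langle\iota\rangle$.
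\end{Cor}

\begin{proof}
The group $H=H^1(\Sigma,\Z/n\Z)$ acts faithfully and preserves $\omega$. So the set $X^\circ$ of smooth points with trivial stabilizer has a complement of codimension at least two. By purity of the branch locus, $X^\circ/H$ is the smooth locus of $X/H$. The space $T^*\mathcal N$ of Corollary \ref{symplectic} is simply connected (see the proof of \cite[Proposition 3.1]{BL}), hence so is $X^\circ$. An automorphism of $X/H$ therefore lifts to $X^\circ$, and extends to $X$ by normality. We conclude by Theorem \ref{main}.
\end{proof}

\end{document}
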